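\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gmn}{\mathcal{G}_{m,n}}
\newcommand{\RLP}{R_{\mathrm{LP}}}
\newcommand{\RKL}{R_{\mathrm{KL}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dn}{\operatorname{dn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\e}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Beyond the LP bound in Grassmannian spaces]{Beyond the linear
programming bound for codes in Grassmannian spaces}
\author{Claude}
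\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic upper bound for Grassmannian codes with the chordal
distance which improves the known bounds by an exponential factor, for every
dimension of the subspaces and every minimal distance. It rests on the fact
that codes in the real projective space never reach the optimal exponent of
Delsarte's linear program. The gain is strictly positive, but not explicit.
\end{abstract}

\maketitle

\section{Introduction}

The {\em linear programming method} of Delsarte bounds the size of a code by
means of a positive definite function which is non-positive at the allowed
distances. For codes on the unit sphere of $\R^n$ with inner products at most
$t$ (see \cite{DGS}), Kabatiansky and Levenshtein \cite{KL} derived from it
the exponent
\[
\RKL(t):=\mathcal H(a(t)),\qquad a(t):=\tfrac12\big((1-t^2)^{-1/2}-1\big),
\]
where $\mathcal H(a):=(1+a)\log(1+a)-a\log a$, together with a refinement for
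small angles. These bounds were improved in 2026 in \cite[Chapter 2]{OAI}.
Salmon \cite[Theorem 1.1]{Sa} then found the limit of the method: the optimum
of the linear program is $e^{n\RLP(t)+o(n)}$, where
\begin{equation}\label{RLP}
t=\frac{K-E}{\ka K},\qquad
\RLP(t)=\frac12+\frac12\log\frac{\sqrt\ka K}{\pi}
+\frac{K\big((1+\ka^2)K'-2E'\big)}{2\pi}.
\end{equation}
Here $K,E$ are the complete elliptic integrals of modulus $\ka$, and $K',E'$
those of modulus $\sqrt{1-\ka^2}$. The map $\ka\mapsto t$ is an increasing
bijection of $]0,1[$.

Let $\Gmn$ be the space of $m$-dimensional subspaces of $\R^n$. Two subspaces
with principal angles $\theta_1,\dots,\theta_m$ are at {\em chordal distance}
$(m-\sum_i\cos^2\theta_i)^{1/2}$, see \cite{CHS}. For a code $C\subset\Gmn$
with minimal distance $\delta$, we set $s:=m-\delta^2$. Bachoc \cite{Ba}
extended the linear programming method to $\Gmn$, and proved that, when $m$
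and $s$ are fixed and $n\to+\infty$,
\begin{equation}\label{Bachoc}
\frac1n\log|C|\lesssim m\,\mathcal H\big(m\,a(\sqrt{s/m})\big).
\end{equation}
Other bounds are due to Barg and Nogin \cite{BN,BN2}. Bachoc, Ben-Haim and
Litsyn \cite{BBL} improved on all of them, by mapping $C$ into a sphere or
into a product of projective spaces. Their embedding, combined with Salmon's
theorem, gives the exponents $j\RLP(\sqrt{s/j})$ for the integers
$s<j\leq m$. To our knowledge nothing better follows from the literature, and
the spherical linear program cannot give more.

In this paper we go below these exponents. The idea is that a code meeting the
linear programming bound must have inner products which oscillate at a
continuum of frequencies, and that no set of points can do so. In section
\ref{sec2} we construct a flexible family of auxiliary functions. In section
\ref{sec3} they give back the exponent $\RLP$, together with a bound on the
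distribution of the inner products. In section \ref{sec4} we perturb them to
exhibit the oscillations. Section \ref{sec5} contains an estimate of
sum-product type which excludes two close frequencies, and in section
\ref{sec6} we derive the following bound:

\begin{theorem}\label{main}
There is a function $\Delta:\,]0,1[\,\to\,]0,+\infty[$ with the following
property. Let $m\geq1$, let $C$ be a code in $\Gmn$ with minimal chordal
distance at least $\delta$, and let $s:=m-\delta^2\in\,]0,m[$. Then, when
$n\to+\infty$,
\begin{equation}\label{ass}
\frac1n\log|C|\lesssim\min_{s<j\leq m}\
j\Big(\RLP\big(\sqrt{s/j}\big)-\Delta\big(\sqrt{s/j}\big)\Big).
\end{equation}
\end{theorem}

The result is new already for the projective space, $m=1$. Our proof is by
contradiction and does not provide a value of $\Delta$. The comparison with
earlier bounds is made in section \ref{sec7}.

The proof does not rely on the theorems of \cite{OAI,Sa}. However, the Laplace
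transform of an auxiliary function and the extremal subharmonic function
behind section \ref{sec2} appear in \cite{Sa}, where they give lower bounds
for the linear program. Section \ref{sec5} adapts ideas from additive
combinatorics: approximate duality \cite{BZ}, Ruzsa's triangle inequality
\cite{TV}, and the discretized sum-product phenomenon \cite{Bo}.

\subsection{Basic facts about codes and zonal polynomials}

For $0<t<1$, we call {\em $t$-code} a set $C$ of unit vectors of $\R^n$ such
that $|p\cdot q|\leq t$ for all $p\neq q$ in $C$. Its maximal size is denoted
by $M(n,t)$. The next reduction is essentially in \cite{BBL}.

\begin{lemma}\label{embed}
If $C$ is as in Theorem \ref{main} and $s<j\leq m$, then
$|C|\leq M(jn,\sqrt{s/j})$.
\end{lemma}

\begin{proof}
Choose orthonormal vectors $e_1,\dots,e_j$ in each subspace of $C$, and form
$p:=j^{-1/2}(e_1,\dots,e_j)\in\R^{jn}$. For two distinct subspaces,
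$\sum_i(e_i\cdot e_i')^2\leq\sum_i\cos^2\theta_i\leq s$. Hence
$|p\cdot p'|\leq\sqrt{s/j}$ by the Cauchy--Schwarz inequality.
\end{proof}

Let $\mu_n(x)$ be the probability density on $[-1,1]$ proportional to
$(1-x^2)^{(n-3)/2}$; we have $\mu_n(0)=O(\sqrt n)$. Let $P_k$ be its
orthogonal polynomials, with $P_k(1)=1$, and $d_k^{-1}:=\int P_k^2\mu_n$.
A function $g=\sum g_kP_k$ with $g_k\geq0$ and $g(1)<\infty$ is called
{\em positive definite}. The matrices $(g(p\cdot q))$ are then positive
semidefinite. Products of such functions are positive definite, and so is
$\cosh(\s x)$ for real $\s$. With $\lambda:=n/2-1$, we have $|P_k|\leq 1$ and
(see \cite{Sz})
\begin{gather}
(1-2xy+y^2)^{-\lambda}=\sum_k\frac{\lambda d_k}{k+\lambda}P_k(x)y^k,
\label{gen}\\
\big((1-x^2)\mu_nP_k'\big)'=-k(k+n-2)\mu_nP_k.\label{ode}
\end{gather}
Laplace's formula $P_k(x)=\int(x+iv\sqrt{1-x^2})^k\mu_{n-1}(v)\,dv$ has an
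integrand whose first factor is at most $e^{-ku/2}$ in modulus, with
$u=(1-x^2)(1-v^2)$. Maximizing $u^{(n-4)/2}e^{-ku/2}$, we obtain
\begin{equation}\label{tail}
|P_k(x)|\mu_n(x)=O(n)\,(n/k)^{(n-4)/2}\qquad(k\geq1).
\end{equation}
We also set $Z_0(\s):=\int e^{n\s x}\mu_n(x)\,dx$. For real $\s$,
$1\leq Z_0(\s)\leq e^{n\s^2/2}$.

Most objects below depend on $n$, although our notation does not show it, and
$n$ may run over a subsequence. A sequence of non-negative numbers is
{\em substantial} if it is at least $e^{-o(n)}$, and {\em negligible} if it is
eventually at most $e^{-cn}$ for some $c>0$. A sequence which is not
substantial has a negligible subsequence.

\section{Profiles and the associated auxiliary functions}\label{sec2}

\subsection{Profiles}

A {\em profile} is a H\"older continuous function
$w:[0,+\infty[\,\to[0,+\infty[$ with compact support, equal to $1$ near $0$.
Profiles do not depend on $n$. For $\re\xi>0$, let
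\begin{equation}\label{zeta}
\zeta(\xi):=1+\frac1\pi\int_0^\infty\frac{w(v)\,dv}{\xi^2+v^2},\qquad
\Phi(\xi):=\int_0^\xi\Big(\zeta(z)-\frac1{2z}\Big)dz.
\end{equation}
Then $\Phi'(\xi)=1-\frac1\pi\int_0^\infty\frac{1-w(v)}{\xi^2+v^2}dv$ extends
continuously to the closed half-plane, and tends to $1$ at infinity. We set
$\rho(\tau):=\re\Phi'(i\tau)$ and $h(\tau):=\re\Phi(i\tau)$. These functions
are even, and Plemelj's formula gives, for $\tau>0$,
\begin{equation}\label{bdry}
\zeta(i\tau)=\rho(\tau)-i\,\frac{w(\tau)}{2\tau},\qquad
h(\tau)=-\int_0^\tau\frac{1-w(v)}{2v}\,dv .
\end{equation}
We attach three numbers to $w$:
\[
t(w):=\Phi'(0),\quad
R(w):=\lim_{\tau\to+\infty}\big(h(\tau)+\tfrac12\log(e\tau)\big),\quad
A(w):=\frac2\pi\int_0^\infty w .
\]
All these objects are affine in $w$. The function $\re\Phi(\xi)-\re\xi$ is the
Poisson integral of $h$. Since $h(\tau)+\frac12\log|e\tau|$ is non-decreasing
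in $|\tau|$,
\begin{equation}\label{U}
U(\xi):=\re\Phi(\xi)+\tfrac12\log|e\xi|\leq\re\xi+R(w).
\end{equation}
If $w\leq1$, then $h$ is non-increasing in $|\tau|$, and therefore
\begin{equation}\label{mono}
h\leq0,\qquad\re\Phi(\s+i\tau)\leq\Phi(\s)\quad(\s\geq0,\ \tau\in\R).
\end{equation}

\begin{lemma}\label{extremal}
Let $t$ and $\ka$ be related by \eqref{RLP}, and let $\tau_+:=K/\pi$,
$\tau_-:=\ka\tau_+$. There is a profile $w_\ka\leq1$, equal to $1$ on
$[0,\tau_-]$, with $t(w_\ka)=t$ and $R(w_\ka)=\RLP(t)$. Its function
$\rho=\rho_\ka$ is non-negative, positive on $[0,\tau_-[$, and vanishes at
$\tau_-$.
\end{lemma}

\begin{proof}
Let $c:=\tau_+^2(1-E/K)$ and
$Q(z):=\sqrt{(z^2+\tau_-^2)(z^2+\tau_+^2)}$, positive for $z>0$. Put
\[
\Theta(\xi):=\frac12+\int_0^\xi\frac{z^2+c}{Q(z)}\,dz .
\]
On the intervals $]0,\tau_-[$, $]\tau_-,\tau_+[$ and $]\tau_+,+\infty[$,
$Q(iv)$ equals respectively $|Q|$, $i|Q|$ and $-|Q|$. The definitions of the
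elliptic integrals, and Legendre's relation $EK'+E'K-KK'=\pi/2$, give
\[
\int_0^{\tau_-}\frac{c-v^2}{|Q(iv)|}\,dv=0,\qquad
\int_{\tau_-}^{\tau_+}\frac{v^2-c}{|Q(iv)|}\,dv
=\tau_+E'-\frac{cK'}{\tau_+}=\frac12 .
\]
In particular $0<c<\tau_-^2$. Hence $w_\ka(\tau):=2\re\Theta(i\tau)$ is $1$ on
the first interval, decreases to $0$ on the second and vanishes on the third.
Moreover $\im\Theta(i\tau)$ is positive on the first and third intervals, and
vanishes on the second. As $\Theta(\xi)-\xi$ is bounded, Poisson's formula
shows that $\Theta=\xi\zeta$. So $\rho_\ka(\tau)=\im\Theta(i\tau)/\tau$ has
the stated signs, and $t(w_\ka)=\Theta'(0)=c/(\tau_-\tau_+)=t$.

An integration by parts gives
$R(w_\ka)=\frac12+\int_{\tau_-}^{\tau_+}(v^2-c)\log v\,dv/|Q(iv)|$. We
substitute $v=\tau_+\dn u$, with modulus $\sqrt{1-\ka^2}$ and
$0\leq u\leq K'$. The function $\ell:=\log(\dn/\sqrt\ka)$ changes sign under
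$u\mapsto K'-u$, and satisfies
$\ell'^2=1+\ka^2-\dn^2-\ka^2\dn^{-2}$ and $\ell''=\ka^2\dn^{-2}-\dn^2$. Thus
\[
\int_0^{K'}\ell\dn^2=-\frac12\int_0^{K'}\ell\ell''
=\frac12\int_0^{K'}\ell'^2=\frac{(1+\ka^2)K'-2E'}2 .
\]
Since
$R(w_\ka)=\frac12+\frac12\log(\sqrt\ka\,\tau_+)+\tau_+\int_0^{K'}\ell\dn^2$,
we find \eqref{RLP}.
\end{proof}

We say that a profile is {\em admissible} if $\rho>0$ on $\R$ and
$\sqrt{A(w)}-\frac12>e^{2R(w)+3}$. Fix a non-zero smooth function $\chi$ with
support in $[1,2]$ and values in $[0,1]$.

\begin{lemma}\label{adm}
Let $w$ be a profile with $\rho\geq0$, and let $0<\e<1$. For all large $T$,
the profile $w(v)+\e\chi(v/T)$ is admissible. This modification increases
$t(w)$ strictly, increases $R(w)$ by less than $\e$, and changes $\Phi'$ by
$O(1/T)$ uniformly.
\end{lemma}

\begin{proof}
The function $\Phi'$ changes by
$\frac\e{\pi T}\int\chi(v)\,dv/((\xi/T)^2+v^2)$. This is $O(1/T)$, and it is
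positive at $\xi=i\tau$ for $|\tau|<T$. For $|\tau|\geq T$, $\rho$ is close to
$1$. Finally $R$ increases by $\e\int\chi(v)\,dv/2v$, and $A$ by a positive
multiple of $\e T$.
\end{proof}

\subsection{An entire function}

\begin{lemma}\label{entire}
Let $w$ be admissible. There are even real continuous functions $\nu=\nu_n$,
supported in $[-1,1]$, whose transforms $L(\xi):=\int e^{n\xi x}\nu(x)\,dx$
satisfy
\begin{equation}\label{Lbound}
|L(\xi)|\leq O(n)\,(1+|\xi|)^{-5}e^{n\re\Phi(\xi)}\qquad(\re\xi\geq0).
\end{equation}
Moreover $L$ is positive on $\R$, has no zero in $\re\xi>0$, and
$\frac1n\log L\to\Phi$ locally uniformly there.
\end{lemma}

\begin{proof}
Poisson's formula for $\Phi'$ gives
$\Phi(\xi)=\frac1\pi\int_0^\infty\log(1+\xi^2/v^2)\rho(v)\,dv$. Define $v_j$
by $\frac n\pi\int_0^{v_j}\rho=j$. The cells $[v_j,v_{j+1}]$ have length of
order $1/n$. Let $L(\xi):=\prod_{j\geq4}(1+\xi^2/v_j^2)$. The last assertions
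are clear, $\frac1n\log L$ being a Riemann sum.

Since $|1+\xi^2u|$ is convex in $u$, the function $l(v):=\log|1+\xi^2/v^2|$
decreases and then possibly increases. We bound $l(v_j)$ by the mean of $l$,
for the measure $\frac n\pi\rho\,dv$, on the cell to the left of $v_j$ in the
decreasing range, and on the cell to its right in the increasing range. At
most one cell is not used. As $l(v)\geq\log|1-|\xi|^2/v^2|$, the mean of $l$
on any cell is at least $-\log(n(1+|\xi|))-O(1)$. Therefore
\[
\prod_{j\geq1}|1+\xi^2/v_j^2|\leq O(n)(1+|\xi|)e^{n\re\Phi(\xi)} .
\]
Dividing by the first three factors gives \eqref{Lbound} for $|\xi|\geq2v_3$.
For $|\xi|\leq2v_3$ we have $n\Phi=O(1)$, and the maximum principle applies.
Since $\re\Phi\leq\re\xi+\max h$, the Paley--Wiener theorem shows that
\begin{equation}\label{inv}
\nu(x):=\frac n{2\pi}\int_\R L(i\tau)e^{-in\tau x}\,d\tau
\end{equation}
has the required properties.
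\end{proof}

\subsection{Positivity of the coefficients}

\begin{proposition}\label{pos}
Let $w$ be admissible and $\eta>0$. For large $n$, there is an even positive
definite polynomial $f$ such that $f(1)\leq e^{nR(w)+o(n)}$ and
\[
|f\mu_n-\nu|\leq e^{\eta n}\mu_n+e^{-n}\quad\text{on }[-1,1].
\]
\end{proposition}

\begin{proof}
Let $c_k:=d_k\int P_k\nu$, which vanishes for odd $k$. By \eqref{gen},
\[
G(y):=\int(1-2xy+y^2)^{-\lambda}\nu(x)\,dx
=\sum_k\frac\lambda{k+\lambda}c_ky^k\qquad(|y|<1).
\]

{\em An integral representation.} Let $y=e^{-\beta+i\theta}$ with $\beta>0$.
By symmetry we may assume $0\leq\theta\leq\pi/2$. Then
$1-2xy+y^2=2y(z-x)$ with $z:=\cosh(\beta-i\theta)$. The point $z$ lies on an
ellipse, whose support function is
$H(\xi):=((\re\xi)^2+|\xi|^2\sinh^2\beta)^{1/2}$. Let $\Gamma_\theta$ be the
ray on which $\xi\sinh(\beta-i\theta)>0$. It lies in the closed first
quadrant, it is real only for $\theta=0$, and $\re(\xi z)=H(\xi)$ on it.
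Euler's integral for $(z-x)^{-\lambda}$ gives
\begin{equation}\label{ray}
G(y)=\frac{(n/2)^\lambda}{\Gamma(\lambda)}\,y^{-\lambda}
\int_{\Gamma_\theta}\xi^{\lambda-1}L(\xi)e^{-n\xi z}\,d\xi .
\end{equation}
The constant in front is $n^{O(1)}e^{n/2}$. By \eqref{U} we have
$U-H\leq R(w)$, and $|\xi|^{-2}e^{4(U-H)}$ is bounded uniformly in $\beta$.
With \eqref{Lbound} this yields
\begin{equation}\label{Gbound}
|G(y)|\leq n^{O(1)}e^{n\beta/2}
\exp\Big((n-4)\max_{\Gamma_\theta}(U-H)\Big).
\end{equation}
Letting $\beta\to0$ in Cauchy's inequality, we obtain
\begin{equation}\label{large}
|c_k|\leq n^{O(1)}(k+1)e^{nR(w)}\quad\text{for all }k.
\end{equation}

{\em The maximum of $U-H$.} The function $V(\xi):=\xi^2(\zeta(\xi)^2-1)$ is
continuous on the closed quadrant, with limits $1/4$ at $0$ and $A(w)$ at
infinity. It is real on the real axis, and
$\im V(i\tau)=\tau\rho(\tau)w(\tau)\geq0$ by \eqref{bdry}. Hence $\im V>0$ in
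the open quadrant, and $V'(\s)>0$ for $\s>0$ by Hopf's lemma.

The function $U-H$ tends to $-\infty$ at $0$ and at infinity. It has no
maximum on the imaginary axis, where its inward normal derivative is
$\rho>0$. At a critical point $\xi\in\Gamma_\theta$ of the open quadrant, we
would have $\zeta(\xi)=\cosh(\beta-i\theta)$. Then
$V(\xi)=(\xi\sinh(\beta-i\theta))^2$ would be real, which is impossible. On the
positive axis, $\zeta'<0$ and $\zeta$ decreases from $+\infty$ to $1$. So
$U-H$ attains its maximum only at the point $\s>0$ where
$\zeta(\s)=\cosh\beta$. Let
\[
\Psi(\beta):=\beta/2+U(\s)-\s\cosh\beta .
\]
Then $-\Psi'(\beta)=\s\sinh\beta-\frac12=\sqrt{V(\s)}-\frac12$. Thus
$\Psi''>0$, and $-\Psi'$ takes all the values in $]0,\sqrt{A(w)}-\frac12[$.
When $\beta\to+\infty$ we have $\s\to0$ and $\s e^\beta\to1$, so that
$\Psi(\beta)\to0$.

{\em Small degrees.} By \eqref{Gbound},
$|c_k|\leq\exp(n\Psi(\beta)+k\beta+o(n))$ for fixed $\beta$ and $k=O(n)$.
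Taking $\beta$ large, we find $a_0>0$ such that
$\sum_{k<a_0n}|c_k|\leq e^{\eta n}$ for large $n$.

{\em Intermediate degrees.} Let $a_1:=e^{2R(w)+3}$. We claim that $c_k>0$ for
all even $k\in[a_0n,a_1n]$ when $n$ is large. By compactness we may assume
that $k/n\to-\Psi'(\beta_0)$ for some $\beta_0>0$. For $y$ in a small complex
neighbourhood of $e^{-\beta_0}$, formula \eqref{ray} also holds with the
positive axis as contour. Its phase converges to
$\Phi(\xi)+\frac12\log\xi-\xi z$, whose second derivative is $\zeta'<0$. By
\eqref{Lbound}, the part of the integral away from the saddle point is
exponentially smaller than the main term. The saddle point method therefore
shows that $G(e^{-\beta})=e^{n\Psi_n(\beta)}$ in a complex neighbourhood of
$\beta_0$, where $\Psi_n$ is holomorphic, real on the real axis, and converges
uniformly to $\Psi$.

Choose a real $\beta_n\to\beta_0$ with $\Psi_n'(\beta_n)=-k/n$. We have
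\[
\frac\lambda{k+\lambda}c_k=\frac1\pi\int_{-\pi/2}^{\pi/2}
G(e^{-\beta_n+i\theta})e^{k(\beta_n-i\theta)}\,d\theta .
\]
By \eqref{Gbound} and the uniqueness of the maximum of $U-H$, the range
$|\theta|\geq\theta_0$ has an exponentially smaller contribution than the
neighbourhood of $0$, for any fixed $\theta_0>0$. Near $0$ the integrand is
\[
\exp\big(n\Psi_n(\beta_n)+k\beta_n-n\Psi_n''(\beta_n)\theta^2/2
+O(n\theta^3)\big).
\]
So the right hand side is equivalent to
$e^{n\Psi_n(\beta_n)+k\beta_n}(2/\pi n\Psi''(\beta_0))^{1/2}$, which proves
the claim.

{\em Large degrees.} By \eqref{tail} and \eqref{large},
$\sum_{k>a_1n}|c_kP_k|\mu_n\leq n^{O(1)}e^{-3n/2}$. In particular
$\sum c_kP_k\mu_n$ converges uniformly. Its sum has the same moments as $\nu$,
hence equals $\nu$. We take $f:=\sum_{a_0n\leq k\leq a_1n}c_kP_k$.
\end{proof}

\begin{corollary}\label{aux}
Let $w$ be admissible and $0<t<t(w)$. For every small enough $\s_0>0$, there
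are $\eta>0$ with $\s_0t+\eta<\Phi(\s_0)$ and even positive definite functions
$g=\sum g_kP_k$ such that
\begin{gather}
g_0=e^{n\Phi(\s_0)+o(n)},\qquad g(1)\leq e^{n(R(w)+\s_0)+o(n)},\label{g1}\\
|g\mu_n-\nu\cosh(n\s_0x)|\leq(e^{\eta n}\mu_n+e^{-n})\cosh(n\s_0x).\label{g2}
\end{gather}
The right hand side of \eqref{g2}, and its integral over $[-1,1]$, are at most
$n^{O(1)}e^{n(\s_0t+\eta)}$, the former for $|x|\leq t$.
\end{corollary}

\begin{proof}
Take $\s_0<t$ so small that $\Phi(\s_0)>\s_0t$, choose $\eta$, and set
$g:=f\cosh(n\s_0x)$. The last assertion follows from
$Z_0(\s_0)\leq e^{n\s_0t}$. It implies that $g_0=\int g\mu_n$ is equivalent to
$L(\s_0)$.
\end{proof}

\section{The LP bound and the distribution of the inner products}\label{sec3}

\begin{proposition}\label{dist}
Every $t$-code $C$ satisfies
\[
\sum_{p\neq q\in C}\frac1{\mu_n(p\cdot q)}\leq|C|\,e^{n\RLP(t)+o(n)}.
\]
In particular $M(n,t)\leq e^{n\RLP(t)+o(n)}$.
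\end{proposition}

\begin{proof}
Fix $\e>0$. Lemma \ref{adm} applied to $w_\ka$ gives an admissible profile
$w\leq1$ with $t(w)>t$ and $R(w)\leq\RLP(t)+\e$. Take $g$ from Corollary
\ref{aux} with $\s_0\leq\e$, and normalize it by $g_0=1$. Shifting the contour
in \eqref{inv} and using \eqref{mono}, we get
$|\nu(x)|\leq n^{O(1)}e^{n(\Phi(\s)-\s|x|)}$ for $\s=0$ and for $\s=\s_0$.
Consequently, for some $c>0$,
\[
|g|\mu_n\leq e^{-cn}\ \text{ on }[-t,t],\qquad\int|g|\mu_n\leq e^{o(n)}.
\]
Let $\phi:=\sum_{k\geq1}g_kP_k/(k(k+n-2))$. This function is even, and by
\eqref{ode},
\[
(1-x^2)\mu_n(x)\phi'(x)=\int_0^x(1-g)\mu_n .
\]
From $\int\phi\mu_n=0$ we have
$\phi(0)=-2\int_0^1\phi'(x)(\int_x^1\mu_n)\,dx$. As
$\int_x^1\mu_n\leq(1-x^2)\mu_n(x)$, it follows that $|\phi(0)|\leq e^{o(n)}$.

Since $\mu_n$ decreases on $[0,1]$, we have $\int_0^x\mu_n\geq x/2$. Hence
$\phi'(x)\geq x/(3\mu_n(x))$ on $[0,t]$. Integrating over $[x-1/n,x]$ when
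$x\geq2/n$, we obtain $\phi(x)-\phi(0)+1\geq n^{-O(1)}/\mu_n(x)$ on $[-t,t]$.
The function
\[
\tilde g:=g-\frac{\phi-\phi(0)+1}{|\phi(0)|+1}
\]
is positive definite, satisfies $\tilde g(1)\leq g(1)+1$, and is at most
$-e^{-o(n)}/\mu_n$ on $[-t,t]$. Now $\sum_{p,q\in C}\tilde g(p\cdot q)\geq0$
gives the announced inequality with $\RLP(t)+2\e$ in place of $\RLP(t)$, and
$\e$ is arbitrary.
\end{proof}

A greedy choice gives $M(n,t)\geq(1-t^2)^{-n/2+o(n)}$, so $\RLP(t)>0$. Also
$\RLP(t)\to0$ when $t\to0$, because $K'=\log(4/\ka)+o(1)$ when $\ka\to0$.

\section{Oscillations of the codes meeting the LP bound}\label{sec4}

In this section we fix $t$, we write $R:=\RLP(t)$, and we assume that $C$ runs
over a sequence of $t$-codes with
\begin{equation}\label{tight}
|C|=e^{nR+o(n)}.
\end{equation}
Let $p,q$ be independent and uniform in $C$. By Proposition \ref{dist},
\begin{equation}\label{binom}
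\E\big[\mathbf 1_{p\neq q}/\mu_n(p\cdot q)\big]\leq e^{o(n)}.
\end{equation}
A {\em weight} is a sequence of positive semidefinite Hermitian matrices
$W(p,q)$, indexed by $C$, such that $|W(p,q)|\leq1$ and $\E W$ is substantial.
We set
\[
Z_W(\xi):=\E\big[W(p,q)e^{n\xi\,p\cdot q}\big].
\]
Note that $Z_W(\bar\xi)=\overline{Z_W(\xi)}$.

\begin{proposition}\label{res}
Let $I\subset\,]0,\tau_-[$ be a compact interval of positive length, and assume
that $\max_I\rho_\ka<x_1\leq\min(1/4,R/8)$. For every weight $W$,
\[
\sup\big\{|Z_W(\s+i\tau)|/Z_0(\s)\ :\ \tau\in I,\ |\s|\leq5x_1\big\}
\]
is substantial.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, the supremum is at most $e^{-cn}$ with $c>0$.
The terms $p=q$ contribute at most $e^{5nx_1}/|C|$ to $Z_W$. After decreasing
$c$, the bound therefore remains true when they are omitted.

{\em A better profile.} Let $\psi\neq0$ be smooth, with values in $[0,1]$ and
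support in the interior of $I$. Adding $2v\psi'(v)$ to a profile adds
$\psi(|\tau|)$ to $h$, does not change $R(w)$, and adds the Poisson integral of
$\psi(|\tau|)$ to $\re\Phi$. So it changes $\Phi'$ by a bounded function, whose
real part is positive at the points $i\tau$ with $|\tau|\notin I$. Let
$c_1>0$ be its value at $0$. Choose a modulus $\ka_0$ with $R(w_{\ka_0})<R$,
and consider, for small $\e>0$,
\[
(1-c_1\e)\,w_\ka(v)+c_1\e\,w_{\ka_0}(v)+2\e v\psi'(v).
\]
This is a profile with $\rho\geq0$, because $w_\ka=1$ and $\rho_\ka>0$ on $I$.
Its parameter $t(\cdot)$ is at least $(1-c_1\e)t+c_1\e>t$, and its parameter
$R(\cdot)$ is less than $R$. Lemma \ref{adm} turns it into an admissible
profile $w$ with
\[
t(w)>t,\qquad R(w)<R,\qquad h(\tau)\leq\e\psi(|\tau|),
\]
whose function $\Phi'$ is within $O(\e)$ of that of $w_\ka$. There are thus
$b,b'>0$, independent of $\e$, such that $\re\Phi'\leq x_1-b'$ on the rectangle
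$[0,b]+iI$ when $\e$ is small. We fix such an $\e<\min(bb',x_1^2,c/3)$.

{\em Decomposition of $\nu$.} Let $\nu_I$ be the part of the integral
\eqref{inv} where $|\tau|\in I$. By \eqref{Lbound},
$|\nu-\nu_I|\leq n^{O(1)}$ and $|\nu_I|\leq n^{O(1)}e^{\e n}$. For
$x\geq x_1$, we replace the segment $iI$ by the three other sides of the
rectangle. On these sides $\re\Phi(\xi)\leq x\re\xi$. By symmetry,
\[
|\nu_I(x)|\leq n^{O(1)}\quad\text{for }|x|\geq x_1 .
\]

Negative powers of $1-x$ and of $1+x$ are Laplace transforms of positive
measures. Hence $1/\mu_n(x)=\int_\R e^{n\s x}d\Pi(\s)$ on $]-1,1[$, for a
positive measure $\Pi$, and $\int Z_0\,d\Pi=2$. Let $u(x)\leq1/\mu_n(x)$ be the
part of this integral where $|\s|\leq4x_1$. For $|x|\leq x_1$,
\[
\int_{\s>4x_1}e^{n\s x}d\Pi(\s)\leq\frac{e^{-4nx_1^2}}{\mu_n(x+x_1)}
\leq\frac{e^{-nx_1^2}}{\mu_n(x)},
\]
and the same holds for $\s<-4x_1$. Since $\e<x_1^2$, we conclude that
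\begin{equation}\label{dec}
|\nu/\mu_n-\nu_Iu|\leq n^{O(1)}/\mu_n\quad\text{on }]-1,1[ .
\end{equation}

{\em The contradiction.} Take $g$ from Corollary \ref{aux}, with
$\s_0<\min(x_1,c/3,R-R(w))$. By Schur's product theorem,
\[
\E\big[W(p,q)g(p\cdot q)\big]\geq g_0\,\E W\geq e^{n\Phi(\s_0)-o(n)}.
\]
We now bound the left hand side from above. The terms $p=q$ contribute at most
$g(1)/|C|\leq1$. For $p\neq q$, we replace $g$ by $\nu_Iu\cosh(n\s_0x)$. By
\eqref{g2}, \eqref{dec} and \eqref{binom}, the total error is at most
$e^{n(\s_0t+\eta)+o(n)}$. The new function is a superposition of the
exponentials $e^{n(\s\pm\s_0\pm i\tau)x}$, with $\tau\in I$ and
$|\s|\leq4x_1$. By our assumption, its contribution is at most
\[
n^{O(1)}e^{\e n}e^{-cn}\int\max_\pm Z_0(\s\pm\s_0)\,d\Pi(\s)
\leq n^{O(1)}e^{n(\e-c+\s_0)}\leq1 .
\]
This contradicts $\Phi(\s_0)>\s_0t+\eta$.
\end{proof}

\begin{corollary}\label{res0}
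For every weight $W$ and every $\eta>0$,
$\sup_{|\tau-\tau_-|\leq\eta}|Z_W(i\tau)|$ is substantial.
\end{corollary}

\begin{proof}
Assume that it is at most $e^{-cn}$ along a subsequence. As
$|Z_W(\xi)|\leq e^{n|\re\xi|}$, the function $\log|Z_W(\xi)|-n|\re\xi|$ is at
most the Poisson integral of its values on the imaginary axis. Hence
$|Z_W|\leq e^{-cn/2}$ on a fixed neighbourhood of $i\tau_-$. Since
$\rho_\ka(\tau_-)=0$, Proposition \ref{res} applies with $I$ arbitrarily close
to $\tau_-$ and $x_1$ arbitrarily small. As $Z_0\geq1$, this is a
contradiction.
\end{proof}

\section{A sum-product estimate in large dimension}\label{sec5}

This section does not involve codes. We denote by $N,N_1,N_2$ standard
Gaussian vectors of $\R^n$, independent of everything else. The event
$|N|>2\sqrt n$ has negligible probability. For a random vector $X$ we set
$\wh X(\xi):=\E e^{i\xi\cdot X}$. We let $X^{[k]}:=\sum_{i=1}^k(X_i-X_i')$,
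where the $X_i,X_i'$ are independent copies of $X$. Its characteristic function
is $|\wh X|^{2k}$.

\subsection{Spread vectors}

We use an exponential version of contiguity. Write $X\lhd Y$ if for every
$c>0$ there is $c'>0$ such that, for large $n$ and every Borel set $S$,
\[
\PP(Y\in S)\leq e^{-cn}\ \Longrightarrow\ \PP(X\in S)\leq e^{-c'n}.
\]
A set of substantial probability for $X$ then has substantial probability for
$Y$. The relation is transitive, and is preserved by measurable maps. It
implies $(X,Y')\lhd(Y,Y')$ when $Y'$ is independent of $X$ and $Y$, as one sees
by applying Markov's inequality to the sections of $S$. By the Cauchy--Schwarz
inequality, it holds when the law of $X$ has a density of $L^2$ norm
$e^{o(n)}$ with respect to the law of $Y$.

\begin{definition}
Let $\omega\geq1$ be fixed. We say that $X$ is {\em $\omega$-spread} if
$X+\omega N\lhd x_0+\sqrt{v+\omega^2}\,N$ for some $x_0\in\R^n$ and
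$v\in[1/2,1]$, which may depend on $n$.
\end{definition}

The relation then holds with any $\omega'\geq\omega$ in place of $\omega$.
Absorbing the summands one at a time, we obtain, for fixed $k$,
\begin{equation}\label{sum}
X^{[k]}+\omega'N\lhd\sqrt{2kv+\omega'^2}\,N\qquad(\omega'\geq\omega).
\end{equation}

The next lemma is a form of the large sieve. The point is that its bound does
not depend on $\e$.

\begin{lemma}\label{sieve}
There is an absolute constant $D$ with the following property. Let $X$ be
$\omega$-spread, let $r\geq1$ and $\e>0$ be fixed, and let $a_n$ be
substantial. For large $n$, the set
$\{\xi:|\xi|\leq r\sqrt n,\ |\wh X(\xi)|\geq a_n\}$ is covered by
$(D\omega r)^n$ balls of radius $\e\sqrt n$.
\end{lemma}

\begin{proof}
The value of $D$ may change from line to line. A $\sqrt n$-separated set
$\{y_j\}$ has at most $(2u+1)^n$ points in a ball of radius $u\sqrt n$, so
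\begin{equation}\label{pack}
\sum_je^{-|y-y_j|^2/4}\leq D^n\quad\text{for all }y.
\end{equation}
Let $\Lambda$ be a maximal $\e\sqrt n$-separated subset of our set, which we
may assume non-empty, and let $\phi(y):=\sum_{\xi\in\Lambda}e^{i\xi\cdot y}$.
Fix $k\geq\max(4,\e^{-2})$, and set $b:=\sqrt{2kv+\omega^2}$. We have
$|\phi|\leq|\Lambda|$ and $\E\phi(X^{[k]})\geq a_n^{2k}|\Lambda|$. Hence
$X^{[k]}$ lies with substantial probability in
$S:=\{y:|\phi(y)|\geq a_n^{2k}|\Lambda|/2\}$.

By \eqref{sum}, with substantial probability $bN$ is within $2\omega\sqrt n$ of
a point of $S$ of norm at most $4b\sqrt n$. A ball of radius $3\omega\sqrt n$
has probability at most $(D\omega/b)^n$ for $bN$. So $S$ contains
$\sqrt n$-separated points $y_1,\dots,y_J$, of norm at most $4b\sqrt n$, with
$J\geq(b/D\omega)^n$.

Let $\tilde\phi(y):=\sum_{\xi\in\Lambda}e^{|\xi|^2/2r^2}e^{i\xi\cdot y}$, so
that $\phi(y)=\E\tilde\phi(y+N/r)$. We have
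\[
\frac{r^2}2|y-y_j|^2\geq\frac14|y-y_j|^2+\frac{|y|^2}{2b^2}-16n .
\]
Using \eqref{pack} for the $y_j$, and then for the $\sqrt n$-separated set
$b\Lambda$, we get
\begin{align*}
\sum_j|\phi(y_j)|^2&\leq\sum_j\E|\tilde\phi(y_j+N/r)|^2
\leq(Drb)^n\,\E|\tilde\phi(bN)|^2\\
&\leq(Drb)^n\sum_{\xi,\xi'\in\Lambda}e^{-b^2|\xi-\xi'|^2/2}
\leq(Drb)^n|\Lambda| .
\end{align*}
The left hand side is at least $J|\Lambda|^2e^{-o(n)}$. Hence
$|\Lambda|\leq(D\omega r)^n$.
\end{proof}

\subsection{Two close frequencies are incompatible}

\begin{proposition}\label{sp}
Let $\omega\geq1$, and let $\mathcal T\subset\,]0,+\infty[$ be compact. There is
$d_0\in\,]0,1[$ with the following property. Let $X,X',Y,Y'$ be independent
and $\omega$-spread. Let $z\in\R^n$ and $\tau_1,\tau_2,\tau_3\in\mathcal T$
depend on $n$, and assume that $d:=|1-\tau_3/\tau_2|$ stays in a compact
subset of $]0,d_0]$. Then
\[
\E\big|\wh{X'}(\tau_3X+\tau_2Y+z)\,\wh{Y'}(\tau_1(X+Y))\big|
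\]
is not substantial.
\end{proposition}

\begin{proof}
Assume that it is substantial; then so is the second moment. We expand the
squared characteristic functions by means of $B:=X'^{[1]}$ and $B':=Y'^{[1]}$,
and we average over $X$ and $Y$ first. This shows that
\[
F(B,B'):=\big|\wh X(\tau_3B+\tau_1B')\,\wh Y(\tau_2B+\tau_1B')\big|
\]
has a substantial mean. Fix $k$ with $kd^2\geq\omega^2$ for all $n$. By
Jensen's inequality, $\E_{B'}(\E_BF^{2k})^2$ is substantial. Let $U,U'$ be
copies of $X^{[k]}$ and $V,V'$ copies of $Y^{[k]}$, all independent. Then
\[
F^{2k}=\E_{U,V}\exp\big(iB\cdot(\tau_3U+\tau_2V)+i\tau_1B'\cdot(U+V)\big),
\]
and therefore $\E_{B'}(\E_BF^{2k})^2$ is equal to
\[
\E\big|\wh{X'}(\tau_3U+\tau_2V)\,\wh{X'}(\tau_3U'+\tau_2V')\,
\wh{Y'}(\tau_1(U+V+U'+V'))\big|^2 .
\]
Put $\alpha:=\tau_3/\tau_2$, $\ell_1:=U+V+U'+V'$ and $\ell_2:=\alpha U+V$. With
substantial probability, both $|\wh{Y'}(\tau_1\ell_1)|$ and
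$|\wh{X'}(\tau_2\ell_2)|$ exceed some substantial sequence. By \eqref{sum},
$|\ell_1|,|\ell_2|\leq24\sqrt{kn}$ except with negligible probability. We apply
Lemma \ref{sieve}. With substantial probability, $\ell_1\in\Lambda_1$ and
$\ell_2\in\Lambda_2$, where each $\Lambda_i$ is a union of at most
$(D_1\sqrt k)^n$ balls of radius $d\sqrt n$. The constant $D_1$, and $D_2$
below, depend only on $\omega$ and $\mathcal T$.

Consider the vectors
\begin{align*}
Y_1&:=\ell_1-\ell_2+(1-\alpha)\omega N_1=(1-\alpha)(U+\omega N_1)+U'+V',\\
Y_2&:=\ell_2+\omega N_2=\alpha U+(V+\omega N_2).
\end{align*}
With substantial probability, $(Y_1,Y_2)$ lies in a set $S\subset\R^{2n}$ which
is a union of at most $(D_1^2k)^n$ products of two balls, of radii
$4\omega d\sqrt n$ and $3\omega\sqrt n$. Thus
\begin{equation}\label{upper}
\vol S\leq(D_2kd)^n .
\end{equation}

On the other hand, \eqref{sum} allows us to replace $U+\omega N_1$ by a
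Gaussian vector of variance at least $k$. After multiplication by $1-\alpha$,
this variance is still at least $kd^2\geq\omega^2$. So \eqref{sum} applies
again to $U'$ and to $V'$, and $Y_1\lhd b_1N$ with $b_1^2\geq k$. Moreover
$V+\omega N_2$ is independent of $(Y_1,U)$, so that
$(Y_1,Y_2)\lhd(Y_1,\alpha U+b_2N_2)$ with $b_2^2\geq k$. The densities of
$b_1N$ and $b_2N_2$ are at most $k^{-n/2}$. It follows that, with substantial
probability, the section of $S$ above $Y_1$ has volume at least
$e^{-o(n)}k^{n/2}$. The set of the points with such a section then has volume
at least $e^{-o(n)}k^{n/2}$. Hence $\vol S\geq e^{-o(n)}k^n$, which contradicts
\eqref{upper} if $D_2d_0<1$.
\end{proof}

\section{An asymptotic bound for the size of Grassmannian codes}\label{sec6}

By Lemma \ref{embed}, Theorem \ref{main} is a consequence of the following
statement.

\begin{theorem}\label{proj}
For all $t\in\,]0,1[$,
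\[
\Delta(t):=\RLP(t)-\limsup_{n\to+\infty}\frac1n\log M(n,t)>0 .
\]
\end{theorem}

Proposition \ref{dist} shows that $\Delta(t)\geq0$. We assume from now on that
$\Delta(t)=0$, so that there is a sequence of $t$-codes satisfying
\eqref{tight}. Let $X$ be uniform in $\sqrt n\,C$.

The oscillations found in Proposition \ref{res} are seen through a factor
$e^{n\s\,p\cdot q}$. We shall remove it by conditioning on a noisy observation
of $X$. For $0\leq\gamma<1$, let $Y_\gamma:=\sqrt\gamma X+\sqrt{1-\gamma}\,N$.
Let $\varphi_\gamma(y|X)$ be its conditional density, and $\varphi_\gamma(y)$
its density, with respect to the standard Gaussian measure $\mathsf g$. Let
$X_y$ have the law of $X$ given $Y_\gamma=y$. A Gaussian integration gives
Mehler's kernel: if $|X|^2=|X'|^2=n$ and $X\cdot X'=nx$, then
\begin{equation}\label{mehler}
\begin{gathered}
\int\varphi_\gamma(y|X)\varphi_\gamma(\pm y|X')\,d\mathsf g(y)
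=M_{\pm\gamma}(x),\\
M_\gamma(x):=(1-\gamma^2)^{-n/2}
\exp\Big(n\frac{\gamma x-\gamma^2}{1-\gamma^2}\Big).
\end{gathered}
\end{equation}
The function $M_\gamma(x)(1-x^2)^{n/2}$ has maximum $1$, attained at
$x=\gamma$.

\begin{lemma}\label{post}
There is $\gamma_0\in\,]0,1/2]$ such that the following holds with
$\omega:=\sqrt{2/\gamma_0}$.
\begin{enumerate}
\item The vector $X$ is $\omega$-spread.
\item Let $\gamma\leq\gamma_0/2$, a sign $\pm$ and a function $B$ with
$|B|\leq1$ depend on $n$. Assume that
$|\int\varphi_\gamma(y)\varphi_\gamma(\pm y)B(y)\,d\mathsf g(y)|$ is
substantial. Then we can choose $y$ so that $|B(y)|$ is substantial, and
$X_y$ and $X_{\pm y}$ are $\omega$-spread.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\gamma_0$ so small that $M_{\gamma_0}(1)\leq|C|$ for large $n$. Since
$M_{\gamma_0}\leq n^{O(1)}/\mu_n$ on $[-t,t]$, \eqref{binom} and \eqref{mehler}
give $\int\varphi_{\gamma_0}^2\,d\mathsf g\leq e^{o(n)}$. Hence
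$Y_{\gamma_0}\lhd N$, which implies the first assertion with $v=1$.

Let $r^2:=\gamma/\gamma_0\leq1/2$, and realize $Y_\gamma$ as
$rY_{\gamma_0}+\sqrt{1-r^2}\,N_1$. Given $Y_\gamma=y$, the vector
$Y_{\gamma_0}$ has the density $\varphi_{\gamma_0}/\varphi_\gamma(y)$ with
respect to the law of $ry+\sqrt{1-r^2}\,N$. Let $J(y)\geq1$ be the $L^2$ norm
of this density. We have
$\int\varphi_\gamma^2J^2\,d\mathsf g=\int\varphi_{\gamma_0}^2\,d\mathsf g$, and
so
\[
\int\varphi_\gamma(y)\varphi_\gamma(\pm y)J(y)J(\pm y)\,d\mathsf g(y)
\leq e^{o(n)}.
\]
We can therefore choose $y$ so that $|B(y)|/(J(y)J(\pm y))$ is substantial.
Then $|B(y)|$ is substantial, and $J(y),J(\pm y)\leq e^{o(n)}$.

Given $Y_\gamma=y$, the vector $Y_{\gamma_0}$ is distributed as a translate of
$a(X_y+\omega_1N)$, where
\[
a=\frac{\sqrt{\gamma_0}\,(1-r^2)}{1-\gamma},\qquad
\omega_1^2=\frac{(1-\gamma_0)(1-\gamma)}{\gamma_0(1-r^2)}\leq\omega^2 .
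\]
As $(1-r^2)/a^2=1-\gamma+\omega_1^2$, the bound on $J(y)$ shows that $X_y$ is
$\omega$-spread, with $v=1-\gamma$. The same holds for $X_{\pm y}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Let $d_0$ be given by Proposition \ref{sp} for this $\omega$ and for
$\mathcal T=[\tau_-/2,2\tau_-]$. Fix $x_1>0$ with
$x_1\leq\min(1/4,R/8,\gamma_0/10)$. Then fix $\eta<d_0\tau_-/8$, so small that
$\rho_\ka<x_1$ on $I:=[\tau_--3\eta,\tau_--2\eta]$. We index the weights by
$\sqrt n\,C$, and we denote by $X',Y,Y'$ independent copies of $X$. We use
section \ref{sec4} three times.

First, Corollary \ref{res0} with $W=1$ gives $\tau_1$, within $\eta$ of
$\tau_-$, such that $|\E\wh X(\tau_1Y)|$ is substantial. The matrix
$W_1(X,Y):=\wh X(\tau_1(X-Y))$ is positive semidefinite, with mean
$\E|\wh X(\tau_1Y)|^2$. So it is a weight.

Second, Corollary \ref{res0} with $W_1$ gives $\tau_2$, within $\eta$ of
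$\tau_-$, such that $\theta(X,Y):=W_1(X,Y)e^{i\tau_2X\cdot Y}$ has a mean of
substantial modulus. The matrix
$W_2(X,X'):=\E_Y\,\theta(X,Y)\overline{\theta(X',Y)}$ is positive semidefinite,
with mean $\E_Y|\E_X\theta|^2$. So it is a weight.

Third, Proposition \ref{res} with $W_2$ gives $\tau_3\in I$ and
$|\s|\leq5x_1$ such that $|Z_{W_2}(\s+i\tau_3)|/Z_0(\s)$ is substantial. Write
$\s=\pm\gamma/(1-\gamma^2)$, with $0\leq\gamma\leq\gamma_0/2$. The function
$M_{\pm\gamma}(x)$ is proportional to $e^{n\s x}$, and
$\int M_{\pm\gamma}\mu_n\geq n^{-O(1)}$. Hence
\[
\big|\E\big[W_2(X,X')e^{i\tau_3X\cdot X'}M_{\pm\gamma}(X\cdot X'/n)\big]\big|
\]
is substantial. By \eqref{mehler}, this is the quantity of Lemma \ref{post} for
\[
B(y):=\E\big[W_2(X_y,X'_{\pm y})e^{i\tau_3X_y\cdot X'_{\pm y}}\big],
\]
where $X_y$ and $X'_{\pm y}$ are independent. Choose $y$ as in that lemma. In
$B(y)$ we insert
\[
\overline{\theta(X',Y)}=\E_{Y'}\,e^{-i\tau_1Y'\cdot(X'-Y)-i\tau_2X'\cdot Y},
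\]
and we average over $X'_{\pm y}$ first. We obtain
\[
|B(y)|\leq\E\big|\wh{X'_{\pm y}}(\tau_3X_y-\tau_2Y-\tau_1Y')\,
\wh X(\tau_1(X_y-Y))\big| .
\]
The right hand side remains substantial for a suitable fixed value of $Y'$.
The vectors $X_y$, $X'_{\pm y}$, $-Y$ and $X$ are $\omega$-spread, the three
frequencies belong to $\mathcal T$, and
\[
\frac\eta{2\tau_-}\leq1-\frac{\tau_3}{\tau_2}\leq\frac{8\eta}{\tau_-}<d_0 .
\]
This contradicts Proposition \ref{sp}.
\end{proof}

The proof of Lemma \ref{embed} also applies to the complex and quaternionic
Grassmannians, with $2jn$ and $4jn$ in place of $jn$. For these spaces,
\eqref{ass} holds with its right hand side multiplied by $2$ and by $4$.

\section{The new bound versus LP}\label{sec7}

Two bounds are given in \cite{BBL}. The first one is $m$ times the bound of
\cite{KL} for spherical codes at $t=\sqrt{s/m}$, which is at least
$m\RLP(\sqrt{s/m})$. The second one is the minimum of
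$\sum_{i=1}^m\RKL(t_i)$ under the constraint $\sum t_i^2=s$. Unequal values of
the $t_i$ do not help:

\begin{lemma}
This minimum equals $\min_{s<j\leq m}j\RKL(\sqrt{s/j})$.
\end{lemma}

\begin{proof}
In the variable $z=1-t^2$ we have
\[
-2\frac{d\RKL}{dz}=k(z):=\frac1z+\int_0^1\frac{dv}{v^{-2}-z}.
\]
Suppose that a minimizer has two distinct non-zero coordinates, corresponding
to $z_1\neq z_2$. Then $k(z_1)=k(z_2)$ and $k'(z_1)+k'(z_2)\leq0$. Let
$u(v):=(v^{-2}-z_1)^{-1}(v^{-2}-z_2)^{-1}$. The first condition reads
$\int_0^1u=1/(z_1z_2)$, and it implies
\[
k'(z_1)+k'(z_2)=(z_1-z_2)^2\Big(\int_0^1u^2-\Big(\int_0^1u\Big)^2\Big)>0,
\]
a contradiction.
\end{proof}

Since $\RLP\leq\RKL$, the bound \eqref{ass} is strictly smaller than
\eqref{Bachoc} and than both bounds of \cite{BBL}, for all $m$ and $s$. It is
also strictly smaller than all the exponents $j\RLP(\sqrt{s/j})$. Here are some
values for $m=2$, computed from \eqref{Bachoc} and from \cite[Table 2]{Sa}. The
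last line is the lower bound $-\frac m2\log(1-s/m)$ of \cite{BN}.
\[
\begin{array}{l|c|c|c}
s&1.125&1.62&1.805\\ \hline
\text{Bound \eqref{Bachoc}}&1.9354&3.1426&3.9769\\
\text{Bound of \cite{BBL}}&1.2490&2.1653&2.8584\\
2\RLP(\sqrt{s/2}),\text{ not attained by Theorem \ref{main}}
&1.2416&2.1579&2.8510\\
\text{Gilbert--Varshamov}&0.8267&1.6607&2.3279
\end{array}
\]

The true exponent remains unknown. The gain $\Delta(t)$ coming from our
argument is presumably very small, and we have not shown that it stays away
from $0$ when $t\to1$. We use the two-sided condition $|p\cdot q|\leq t$, so we
make no claim about general spherical codes or sphere packings. Finally, for
$m\geq2$ we have not determined the optimum of the linear program in several
variables introduced in \cite{Ba}.

\end{document}
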